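\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist{noitemsep,topsep=4pt}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
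\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\hX}{\hat{\mathcal{X}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title{Global existence and ergodicity for stochastic\\ Yang--Mills--Higgs in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chandra, Chevyrev, Hairer and Shen constructed the Langevin dynamic of Yang--Mills--Higgs (YMH) theory on $\T^3$ as a Markov process on gauge orbits, up to a possible explosion, and conjectured that it has an invariant measure. We prove this conjecture for every compact semisimple structure group and every Higgs representation, including pure Yang--Mills theory. The process never explodes, comes down from infinity, and converges to its unique invariant measure exponentially fast in total variation, uniformly in the initial condition. This constructs the 3D YMH measure in finite volume by stochastic quantisation. The proof shows that every non-flat Yang--Mills connection on $\R^3$ with bounded curvature is unstable, and that the noise converts this instability into damping at every small scale.
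\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the long-time behaviour of the Langevin dynamic for Euclidean Yang--Mills--Higgs (YMH) theory on $\T^3$. Fix a compact Lie group $G$, an invariant inner product on its Lie algebra $\g$, a finite-dimensional orthogonal representation $\V$ of $G$ (possibly zero), and $m^2\in\R$. The YMH measure is the formal expression
\begin{equation}\label{e:measure}
\exp\Big(-\int_{\T^3}|F_A|^2+|\dd_A\Phi|^2+m^2|\Phi|^2+\tfrac12|\Phi|^4\Big)\,\dd A\,\dd\Phi\;,
\end{equation}
where $A$ is a connection on the trivial $G$-bundle, $F_A$ is its curvature, and $\Phi$ is a $\V$-valued field.

Parisi and Wu \cite{PW} proposed to define \eqref{e:measure} as the equilibrium of the stochastic gradient flow of the action. With a DeTurck term, counterterms, and a space-time white noise $\xi$ mollified at scale $\varepsilon$, this flow is
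\begin{equation}\label{e:SYMH}
\begin{split}
\partial_tA_i&=\Delta A_i+[A_j,2\partial_jA_i-\partial_iA_j+[A_j,A_i]]-\mathbf B((\partial_i\Phi+A_i\Phi)\otimes\Phi)+C^\varepsilon_AA_i+\xi_i^\varepsilon\;,\\
\partial_t\Phi&=\Delta\Phi+2A_j\partial_j\Phi+A_j^2\Phi-|\Phi|^2\Phi+C^\varepsilon_\Phi\Phi+\xi_\Phi^\varepsilon\;,
\end{split}
\end{equation}
where $\scal{\mathbf B(u\otimes v),h}=\scal{u,hv}$. Chandra, Chevyrev, Hairer and Shen \cite{CCHS} used regularity structures \cite{Hai14} to take $\varepsilon\to0$ for short times. They found counterterms that make the limit gauge covariant in law, and obtained a Markov process on gauge orbits. In \cite[Sec.~1.2]{CCHS} they conjectured that this process has an invariant measure, and noted that even non-explosion was unknown. We prove both statements when $\g$ is semisimple.

For equations such as the dynamical $\Phi^4_3$ model, global bounds rest on the fact that the deterministic flow damps every large field. The Yang--Mills flow does not. Already on the trivial $SU(2)$-bundle over $\T^3$ it has stationary solutions with arbitrarily large constant curvature.

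We use instability in place of damping. A large field lives on a small length scale, where the noise is weak. It is only polynomially weak, however, so exponential growth along an unstable direction makes it felt very quickly. We show that every non-trivial critical point that can appear at small scales has such a direction. The dynamic is therefore forced to dissipate energy near every point of large curvature. In three dimensions, this leads to a pointwise bound on the curvature which does not depend on the initial condition.

\subsection{Outline of the paper}

Section~\ref{sec:det} is deterministic. It shows that forced dissipation implies decay of the curvature, that critical points are unstable, and that a connection with bounded curvature on a large torus has a bounded global gauge.

In Section~\ref{sec:rescaled} we magnify \eqref{e:SYMH} by a factor $N$. The noise then has strength $N^{-1/2}$, and we expand the solution to first order in this parameter over one unit of time, uniformly in the volume.

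Section~\ref{sec:scale} is the core of the paper. We smooth the solution by the deterministic flow and obtain a smooth path which solves the YMH flow with a small random forcing. We show that this path cannot stay close to a critical point in any region of space-time. It follows that a field which is under control at scale $1/N$ is soon under control at scale $2/N$.

In Section~\ref{sec:Markov} we iterate this over all scales to obtain global existence, and deduce ergodicity by a coupling.

\subsection{Related works and open problems}

In two dimensions, the Markov process was constructed locally in time in \cite{CCHS2}. Global existence was proved for pure Yang--Mills in \cite{CS1}, together with invariance of the known Yang--Mills measure, and for the Abelian Higgs model in \cite{BC}. Very recently, Bringmann, Cao, Hairer and Zhao \cite{BCHZ} proved global existence and unique ergodicity for non-Abelian YMH on $\T^2$, for all compact connected groups. Their work is the closest to ours. It develops a covariant paracontrolled calculus and combines it with the decay of the action. It also already uses the fact that the noise drives the dynamic away from Yang--Mills connections.

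In three dimensions, \cite{CC} gives another state space, \cite{CS2} proves that the gauge covariant renormalisation is unique, and \cite{CQS} treats the scaling limit of the Abelian lattice dynamic. Classical constructive results include the Abelian Higgs model \cite{King} and ultraviolet stability of the pure lattice theory \cite{Bal}. Rescaling a large field so that the noise becomes small is the strategy of Chevyrev and Gubinelli \cite{CG}. They assume that the deterministic equation is coercive, and list 3D Yang--Mills as an open case.

Several ingredients of our proof have older sources. The use of $*F_A$ as a variation appears in Stern \cite{Stern}, following the method of \cite{BL}; there the curvature satisfies integrability conditions, which we cannot assume. The unstable mode of a constant field is that of Nielsen and Olesen \cite{NO}. Escape from unstable equilibria is a classical subject \cite{Pem}, and the idea that the set of trajectories which fail to escape is thin is used in \cite{JGNKJ}. We prove thinness by the logarithmic convexity method of Agmon and Nirenberg \cite{AN}. Our point selection is a doubling argument as in \cite{PQS}. Our coupling is in the spirit of \cite{Hai02,HM}.

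Some questions remain. We do not treat groups with a centre of positive dimension. We do not prove reversibility or reflection positivity, and we do not compare the invariant measure with lattice models. Our bounds are not uniform in the size of the original torus, so they say nothing about the theory on $\R^3$.

\subsection{Notation and conventions}\label{sec:notation}

\emph{From now on $\g$ is semisimple.} The constants $c,C>0$, and those implicit in $\lesssim$, depend only on the data above and on the choices made in \cite{CCHS}. The letter $N$ denotes a power of two and $\T_N=\R^3/N\Z^3$. Fields on $\T_N$ are also viewed as periodic fields on $\R^3$. We write $\|\cdot\|$ and $\scal{\cdot,\cdot}$ for the spatial $L^2$ norm and product, and $B_r$ for the ball of radius $r$ about $0$. For $z=(t,p)$ we set $Q(z,r)=[t-r^2,t]\times(p+B_r)$. The symbol $u*v$ stands for a $G$-equivariant bilinear expression with constant coefficients.

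\paragraph{The action.} Let $E=\g^3\oplus\V$ and $X=(A,\Phi)$. Gauge transformations act by $g\cdot X=gX-((\dd g)g^{-1},0)$, where $gX$ is the linear action on $E$. Set
\[
\K(X)=\big(F_A,\ \dd_A\Phi,\ |\Phi|^2/\sqrt2\big)=\mathsf dX+\tfrac12q(X,X)\;,
\]
where $\mathsf dX=(\dd A,\dd\Phi,0)$ and $q$ is symmetric, bilinear and of order zero. Define $D_X=\mathsf d+q(X,\cdot)$, and define the symmetric matrix $M(\K)$ by $\scal{M(\K)a,b}=\scal{\K,q(a,b)}$. The negative gradient and the Hessian of $\frac12\|\K(X)\|^2$ are
\[
V(X)=-D_X^*\K(X)\;,\qquad H_X=D_X^*D_X+M(\K(X))\;.
\]
We write $\Q_X(a,b)=\scal{D_Xa,D_Xb}+\scal{M(\K(X))a,b}$ and $\Q_X(a)=\Q_X(a,a)$.

Let $a=X-X'$, $\bar X=\frac12(X+X')$ and $\bar\K=\frac12(\K(X)+\K(X'))$. Since $\K$ is quadratic,
\begin{gather}
\K(X)-\K(X')=D_{\bar X}a\;,\qquad V(X)-V(X')=-D_{\bar X}^*D_{\bar X}a-M(\bar\K)a\;,\label{e:diff}\\
V(X)-V(X')+H_{X'}a=-\tfrac12D_{X'}^*q(a,a)-M\big(\K(X)-\K(X')\big)a\;.\label{e:rem}
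\end{gather}
For a compactly supported $\g$-valued one-form $a$, we have the Weitzenb\"ock identity
\begin{equation}\label{e:Weitz}
\|\dd_Aa\|^2+\|\dd_A^*a\|^2=\|\nabla_Aa\|^2+W_A(a)\;,\qquad W_A(a)=\sum_{j,k}\scal{[F_{jk},a_j],a_k}\;,
\end{equation}
and $\Q_{(A,0)}((a,0))=\|\dd_Aa\|^2+W_A(a)$.

\paragraph{The state space.} Let $(\CS,\Sigma)$ be the state space of \cite{CCHS}, with the exponents chosen at the start of \cite[Sec.~5]{CCHS}. In particular $\eta\in(-\frac23,-\frac12)$ and $\hat\beta=\beta+2(1-\delta)\in(-\frac12,0)$. Write $\CP_t=e^{t\Delta}$ and $\CN_tx=\CP_tx\otimes\nabla\CP_tx$. The part of $\Sigma$ which controls existence times is
\[
\Theta(x,y)=|x-y|_{\CC^\eta}+|\CN x-\CN y|_{\CB}\;,\qquad |u|_{\CB}=\sup_{t\in(0,1)}t^\delta|u_t|_{\CC^\beta}\;,\qquad\Theta(x)=\Theta(x,0)\;.
\]
We use two facts from \cite[Lems~2.25, 2.34--2.36]{CCHS}. Here and below $\kappa>0$ is small.
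\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The maps $(x,u)\mapsto\CP x\otimes\nabla\CP u$ and $(x,u)\mapsto\CP u\otimes\nabla\CP x$ are bounded from $\CC^\eta\times\CC^{-\kappa}$ to $\CB$. Addition $\CS\times\CC^{-\kappa}\to\CS$ is continuous and maps bounded sets to bounded sets.
\item\label{S2} If $|g|_{\CC^1}+\Theta(x)+\Theta(y)\lesssim1$, then $\Theta(g\cdot x,g\cdot y)\lesssim\Theta(x,y)$.
\end{enumerate}

\paragraph{The Markov process.} With the gauge covariant counterterms, the solutions to \eqref{e:SYMH} converge in probability to a continuous $\CS$-valued process, which is sent to a cemetery state $\dagger$ when $\Sigma$ diverges \cite[Thms~1.7, 1.9]{CCHS}. We say that this process \emph{solves SYMH}. Let $\pi\colon\CS\to\OO$ be the projection onto gauge orbits.

A \emph{generative} process \cite[Def.~7.2]{CCHS} solves SYMH between the terms of a sequence of stopping times, and jumps within its orbit at these times. It is killed at their limit, which is allowed to be finite only if the whole orbit blows up there. By \cite[Thm.~7.5]{CCHS}, there is a generative process starting from every $x\in\CS$, and the law of its projection depends only on $\pi x$. These laws form a Markov process on $\OO\sqcup\{\dagger\}$, whose transition function we denote by $P_t$.

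\subsection{Main theorems}

We measure the size of an orbit $o\in\OO$ by $\Theta(o)=\inf_{x\in o}\Theta(x)$.\footnote{The sets $\{\Theta<K\}$ are Souslin subsets of the Hausdorff space $\OO$, and are therefore universally measurable.}

\begin{theorem}[Global existence]\label{thm:global}
Let $\g$ be semisimple, and let $\V$ and $m^2$ be arbitrary.
\begin{enumerate}[label=(\roman*)]
\item The Markov process does not explode: $P_t(o,\OO)=1$ for all $o\in\OO$ and $t\ge0$.
\item There exist $c,C>0$ such that, for all $t>0$ and $K\ge C(1+t^{-2})$,
\[
\sup_{o\in\OO}P_t\big(o,\{\Theta>K\}\big)\le\exp(-K^c)\;.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Ergodicity]\label{thm:ergodic}
Under the same assumptions, $P_t$ has a unique invariant probability measure $\mu$ on $\OO$. There exist $c,C>0$ such that, for all $t\ge0$ and $K\ge C$,
\[
\sup_{o\in\OO}\|P_t(o,\cdot)-\mu\|_{\mathrm{TV}}\le Ce^{-ct}\;,\qquad\mu(\Theta>K)\le\exp(-K^c)\;.
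\]
\end{theorem}

\begin{remark}
The inner product on $\g$ is arbitrary, so the gauge coupling need not be small. Uniformity in $o$ cannot hold for all compact groups: if $G=U(1)$ and $\V=\{0\}$, the curvature solves a linear heat equation. Both theorems concern orbits, and we change gauge repeatedly along the way. We make no claim about the lifetime of \eqref{e:SYMH} in a single gauge.
\end{remark}

The geometric input is the following result. Call a smooth Yang--Mills connection \emph{stable} if $\|\dd_Aa\|^2+W_A(a)\ge0$ for all compactly supported $a$.

\begin{theorem}[Instability]\label{thm:Liouville}
Let $\g$ be compact and semisimple. Then every stable Yang--Mills connection on $\R^3$ with bounded curvature is flat.
\end{theorem}

\section{The forced Yang--Mills--Higgs flow}\label{sec:det}

A \emph{path} is a continuous map $Y=(A,\Phi)\colon[0,T]\times\R^3\to E$ which is smooth on each of finitely many closed time slabs covering its domain. We write
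\[
f=\partial_tY-V(Y)\;,\qquad\K=\K(Y)\;,\qquad k=|\K|\;,
\]
and call $f$ the \emph{forcing}. There is no DeTurck term here. By \emph{passing to units of $r$} we mean replacing $Y$ by $rY(r^2t,rp)$. This multiplies $\K$ by $r^2$, and $V$ and $f$ by $r^3$.

\subsection{Local estimates}

\begin{lemma}\label{lem:local}
There exist $c,C_0,C_1>0$ such that the following hold for every path.
\begin{enumerate}[label=(\roman*)]
\item\label{l:double} If $Y$ is periodic, $k(0,\cdot)\le r^{-2}$, and $|\nabla_A^jf|\le r^{-3-j}$ for $j\le1$, then $k\le2r^{-2}$ for $t\le cr^2$.
\item\label{l:Shi} If $k\le4$ and $|\nabla_A^jf|\le1$ for $j\le5$ on $Q(z,1)$, then $|\nabla_A^j\K(z)|\le C_1$ for $j\le4$.
\item\label{l:energy} If $|f|\le R^{-3}$ on $Q(z,2R)$, then $\int_{Q(z,R)}|V(Y)|^2\le C_0\big(R^{-2}\int_{Q(z,2R)}k^2+R^{-1}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial_t\K=D_Y(V(Y)+f)$. Commuting derivatives and using the Bianchi identity,
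\[
(\partial_t-\Delta_A)\K=\K*\K+\Phi*\nabla_A\K+\Phi*\Phi*\K+\nabla_A*f+\Phi*f\;.
\]
Let $u_j=|\nabla_A^j\K|^2$. Since $|\Phi|^2\lesssim k$,
\[
(\partial_t-\Delta)u_0\le-u_1+C\big(k^3+k|\nabla_Af|+k^{3/2}|f|\big)\;,
\]
and the maximum principle gives (i).

For (ii), suppose that $1\le j\le4$ and that $u_0,\dots,u_{j-1}$ are bounded on a cylinder. We differentiate the equation for $\K$, using that $\nabla_A\Phi$ is a component of $\K$ and that $\partial_tA=\nabla_A*\K+\Phi*\K+f^A$. This gives
\[
(\partial_t-\Delta)u_j\le-u_{j+1}+C(1+u_j)\;,\qquad(\partial_t-\Delta)u_{j-1}\le-u_j+C\;.
\]
For a cutoff $\chi$ and a large constant $C'$, it follows that $(\partial_t-\Delta)(\chi^2u_j+C'u_{j-1})\lesssim1$. Hence $u_j$ is bounded on a smaller cylinder.

For (iii), let $\chi$ be a cutoff equal to $1$ on $Q(z,R)$ and vanishing near the parabolic boundary of $Q(z,2R)$. Then
\[
\frac{\dd}{\dd t}\frac12\int\chi^2k^2\le-\int\chi^2\,V\cdot(V+f)+\frac CR\int\chi k|V+f|+\frac C{R^2}\int\chi k^2\;.
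\]
We integrate in time and apply Young's inequality.
\end{proof}

\subsection{From dissipation to decay}

\begin{definition}
Let $k\colon[0,T]\times\R^3\to[0,\infty)$. A point $z$ is a \emph{$\Lambda$-peak of radius $r$} if $k(z)=r^{-2}$, the cylinder $Q(z,\Lambda r)$ lies in the domain, and $k\le4r^{-2}$ on this cylinder.
\end{definition}

We will use the next proposition twice: to prove Theorem~\ref{thm:Liouville}, and to control the stochastic flow.

\begin{proposition}\label{prop:decay}
Let $C_0>0$ and let $\Lambda$ be sufficiently large depending on $C_0$. Let $k,v\ge0$ be measurable functions on $[0,T]\times\R^3$ with $k$ bounded. Suppose that
\begin{enumerate}[label=(\alph*)]
\item\label{d:a} $\int_{Q(z,\Lambda r)}v\ge(\Lambda r)^{-1}$ for every $\Lambda$-peak $z$ of radius $r$;
\item\label{d:b} $\int_{Q(z,R)}v\le C_0\big(R^{-2}\int_{Q(z,2R)}k^2+R^{-1}\big)$ whenever $Q(z,2R)$ lies in the domain.
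\end{enumerate}
Then $k(t,p)\le\Lambda^{40}/t$ everywhere.
\end{proposition}

\begin{proof}
Suppose that $k(z)\ge r^{-2}$ and that $Q(z,2\Lambda'r)$ lies in the domain, for some $\Lambda'\ge1$. Then there is a $\Lambda'$-peak $z'$ of radius $r'\le r$ with $Q(z',\Lambda'r')\subset Q(z,2\Lambda'r)$. Indeed, we may assume $k(z)=r^{-2}$. If $z$ is not a peak, there is $z_1\in Q(z,\Lambda'r)$ with $r_1=k(z_1)^{-1/2}<r/2$, and $Q(z_1,2\Lambda'r_1)\subset Q(z,2\Lambda'r)$. We repeat this, and the process stops because $k$ is bounded. In particular, by \ref{d:a},
\begin{equation}\label{e:forced}
k(z)\ge r^{-2}\quad\Longrightarrow\quad\int_{Q(z,2\Lambda r)}v\ge(\Lambda r)^{-1}\;,
\end{equation}
provided the cylinder lies in the domain.

If the conclusion fails, the same selection produces a $\Lambda^{19}$-peak $z_*$. The hypotheses are invariant under $(k,v)\mapsto(r^2k,r^6v)(r^2t,rp)$, so we may assume that its radius is $1$. Put $I(R)=\int_{Q(z_*,R)}v$ and let $1\le R\le\Lambda^{19}/4$. By \eqref{e:forced} and \ref{d:b}, with constants depending on $C_0$,
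\begin{equation}\label{e:Ibounds}
I(2\Lambda)\ge\Lambda^{-1}\;,\qquad I(R)\lesssim R^3\;.
\end{equation}
For $r\le R/\Lambda$, let $Z_r=\{k\ge r^{-2}\}\cap Q(z_*,2R)$. Take a maximal disjoint family of cylinders $Q(z,2\Lambda r)$ with $z\in Z_r$. They lie in $Q(z_*,4R)$, so by \eqref{e:forced} there are at most $\Lambda rI(4R)$ of them. By maximality, $|Z_r|\lesssim(\Lambda r)^6I(4R)$. Summing over $r=2^{-j}r_0$ with $r_0=R\Lambda^{-4}$ and $j\ge0$, we get
\[
\int_{Q(z_*,2R)}k^2\lesssim r_0^{-4}R^5+\Lambda^6r_0^2\,I(4R)\;.
\]
Hence \ref{d:b} gives
\[
I(R)\lesssim\Lambda^{16}R^{-1}+\Lambda^{-2}I(4R)\;.
\]
We iterate this $30$ times starting from $R=\Lambda^{18}$, and then use the upper bound in \eqref{e:Ibounds}. The result is $I(\Lambda^{18})\lesssim\Lambda^{-2}+\Lambda^{-60}\Lambda^{54}$. For large $\Lambda$ this contradicts the lower bound in \eqref{e:Ibounds}.
\end{proof}

\subsection{Instability of critical points}

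In the radial gauge $p_jA_j=0$ one has $A_j(p)=\int_0^1sp_iF_{ij}(sp)\,\dd s$. We use the standard consequence that bounds on $\nabla_A^j\K$ for $j\le4$ on a ball give $\CC^4$ bounds on $X$ in this gauge.

\begin{proof}[Proof of Theorem~\ref{thm:Liouville}]
Let $\sB$ be the Hodge dual of $F_A$, so that $\dd_A\sB=0$ and $\dd_A^*\sB=0$. For $u\in\CC_c^\infty$ and $a=u\sB$, we then have $\|\dd_Aa\|^2+\|\dd_A^*a\|^2=\int|\nabla u|^2|\sB|^2$. Stability gives $-W_A(a)\le\|\dd_Aa\|^2$. By \eqref{e:Weitz}, $\|\nabla_Aa\|^2\le2\int|\nabla u|^2|\sB|^2$, and therefore
\[
\int u^2|\nabla_A\sB|^2\le6\int|\nabla u|^2|\sB|^2\;.
\]
So the time-independent functions $k=|\sB|$ and $v=|\nabla_A\sB|^2$ satisfy hypothesis \ref{d:b} of Proposition~\ref{prop:decay}. If \ref{d:a} holds for some large $\Lambda$ and all $T$, then letting $T\to\infty$ gives $\sB=0$.

Otherwise, by translating and rescaling, we find for every large $\Lambda$ a stable Yang--Mills connection with
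\[
|\sB(0)|=1\;,\qquad|\sB|\le4\text{ on }B_\Lambda\;,\qquad\int_{B_\Lambda}|\nabla_A\sB|^2\le\Lambda^{-3}\;.
\]
By Lemma~\ref{lem:local}\ref{l:Shi}, a subsequence converges in $\CC^3_{\mathrm{loc}}$ in the radial gauge. The limit is stable, and its curvature is parallel and non-zero. Thus the $F_{jk}$ are constant and $A_j=\frac12p_iF_{ij}$. Moreover the $F_{jk}$ commute, since $[F_{jk},\sB]=[\nabla_j,\nabla_k]\sB=0$.

As $\g$ has trivial centre, there is a unit vector $e$ in its complexification with $[F_{jk},e]=\mathrm i\,\omega_{jk}e$ for a real two-form $\omega\ne0$. After a rotation, $\omega=b\,\dd p_1\wedge\dd p_2$ with $b>0$. Extend all quadratic forms to Hermitian forms, and take
\[
a=u\,e\,(\dd p_1-\mathrm i\,\dd p_2)/\sqrt2\;,\qquad u=\exp\big(-b(p_1^2+p_2^2)/4-\epsilon p_3^2\big)\;.
\]
Then $W_A(a)=-b\|u\|^2$ and $\|\nabla_Aa\|^2=(b+\epsilon)\|u\|^2$. For $0<\epsilon<b$, \eqref{e:Weitz} gives
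\[
\|\dd_Aa\|^2+W_A(a)\le\|\nabla_Aa\|^2+2W_A(a)<0\;.
\]
Cutting off $a$ and taking its real or imaginary part contradicts stability.
\end{proof}

\begin{corollary}\label{cor:unstable}
There exists $\lambda\in(0,1)$ with the following property. Let $X$ be smooth on $B_{1/\lambda}$ and satisfy $|V(X)|\le\lambda$ and $|\nabla_A^j\K(X)|\le C_1$ for $j\le4$ there. Suppose that $\sup_{B_1}|\K(X)|\ge\frac12$. Then there is $\psi\in\CC_c^\infty(B_{1/\lambda},E)$ with
\[
\|\psi\|=1\;,\qquad\|\nabla_A\psi\|\le1/\lambda\;,\qquad\Q_X(\psi)\le-\lambda\;.
\]
\end{corollary}

\begin{proof}
Take counterexamples with $\lambda\to0$, in the radial gauge. A subsequence converges in $\CC^3_{\mathrm{loc}}$ to a field $X$ on $\R^3$ with $V(X)=0$, and with $\K(X)$ bounded and non-zero. Moreover $\Q_X\ge0$ on $\CC_c^\infty$, since a negative direction for $X$ would serve for all late terms of the subsequence.

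The equation for $\Phi$ gives $\Delta|\Phi|^2\ge2|\Phi|^4$. Evaluating this at a maximum of $|\Phi|^2-\epsilon|p|^2$ and letting $\epsilon\to0$ shows that $\Phi=0$. Hence $A$ is a stable non-flat Yang--Mills connection with bounded curvature. It is smooth in a suitable gauge by elliptic regularity \cite{Uhl}, which contradicts Theorem~\ref{thm:Liouville}.
\end{proof}

\subsection{Global gauge fixing}

This is the second place where semisimplicity is used.

\begin{lemma}\label{lem:gauge}
Let $r\le N/4$ be a power of two, and let $X$ be a smooth field on $\T_N$ with $|\K(X)|_\infty\le r^{-2}$. Then there is a smooth $g\colon\T_N\to G$, depending measurably on $X$, such that $|g\cdot X|_\infty<C/r$. The constant does not depend on $N$ or $r$.
\end{lemma}

\begin{proof}
The bound on $\Phi$ is part of the hypothesis, and by scaling we may take $r=1$. It suffices to construct $g$ with values in the simply connected group $\tilde G$ with Lie algebra $\g$. This group is compact, and $\pi_1(\tilde G)=\pi_2(\tilde G)=0$.

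For $d\le3$, every $\ell$-Lipschitz map $\partial[0,1]^d\to\tilde G$ extends to $[0,1]^d$ with a Lipschitz constant depending only on $\ell$. Indeed, each such map is null-homotopic, so it has some Lipschitz extension. By Arzel\`a--Ascoli, each is uniformly close to one of finitely many of them, and can be joined to that one along short geodesics.

Divide $\T_N$ into unit cubes. On each cell $\sigma$, the radial gauge gives $u_\sigma$ with $|u_\sigma\cdot A|\lesssim1$. Set $g=1$ at the vertices. Suppose that $g$ is defined and Lipschitz on the $(d-1)$-skeleton, and that the tangential part of $g\cdot A$ is bounded there by a constant. On the boundary of a $d$-cell $\sigma$, the map $v=gu_\sigma^{-1}$ satisfies $g\cdot A=v\cdot(u_\sigma\cdot A)$. It therefore has a bounded Lipschitz constant. Extend it to $\sigma$ and put $g=vu_\sigma$. After three steps we have a Lipschitz $g$ with $|\dd g-gA|\lesssim1$, where $\tilde G$ is viewed as a matrix group.

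Now mollify $g$ and project back to $\tilde G$. Since $gA$ is continuous and tangent to $\tilde G$ at $g$, the bound on $\dd g-gA$ is preserved up to a constant once the mollification scale is small. Finally, the conclusion is an open condition on $g$ in $\CC^1$, so we can take the first admissible element of a fixed countable dense set.
\end{proof}

\section{The rescaled equation}\label{sec:rescaled}

For a field $X$ on $\T^3$, let $X^{(N)}(t,p)=N^{-1}X(t/N^2,p/N)$. Let $\CS_N$ be the image of $\CS$ under this map. We define $\Theta$ on $\CS_N$ by the same formula as before, so that it involves only lengths and times up to $1$. The bilinear bound in \ref{S1} and the bound \ref{S2} come from heat kernel and product estimates on $\R^3$, so they hold uniformly in $N$.

The rescaling multiplies the two terms in $\Theta$ by at most $CN^{-1-\eta}$ and $CN^{-1-\hat\beta}$. In the opposite direction, we use that $|\CP_tx|_{\CC^1}\lesssim|x|_{\CC^\eta}$ for $t\ge1$. This gives, for $x\in\CS$,
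\begin{gather}
\Theta(x^{(N)})\lesssim N^{-1/3}\Theta(x)\;,\label{e:up}\\
\Theta(x^{(N)})\le1\quad\Longrightarrow\quad\Theta(x^{(N/2)})\lesssim\Theta(x^{(N)})\quad\text{and}\quad\Theta(x)\lesssim N^3\;.\label{e:down}
\end{gather}

\subsection{Mass renormalisation}

Write $X\partial X+X^3$ for the nonlinear terms in \eqref{e:SYMH}. Consider on $\T_N$ the equation
\begin{equation}\label{e:N}
\partial_tX=\Delta X+X\partial X+X^3+\big(s^2C^\varepsilon_{1,N}+s^4C^\varepsilon_{2,N}+\mm\big)X+s\,\xi^\varepsilon\;.
\end{equation}
Here $C^\varepsilon_{j,N}\in L(E,E)$ are the BPHZ operators of \cite[Prop.~5.7]{CCHS}, built from the same truncated heat kernel for every $N$. The operator $\mm$ has the same block form. By \cite[Thm.~5.1]{CCHS} and its proof, which applies on any fixed torus, the solutions converge as $\varepsilon\to0$. This remains true if $(s,\mm)$ depends on $\varepsilon$ and converges, and the limit depends only on the limit of $(s,\mm)$. We call it the solution to \eqref{e:N}.

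\begin{lemma}\label{lem:mass}
If $X$ solves SYMH, then $X^{(N)}$ solves \eqref{e:N}, driven by the rescaled white noise, with $s=N^{-1/2}$ and $\mm=\mm_N$, where $|\mm_N|\lesssim N^{-1}$.
\end{lemma}

\begin{proof}
Let $D_1^\varepsilon=\frac12C^\varepsilon_{1,N}-C^{2\varepsilon}_{1,2N}$ and $D_2^\varepsilon=C^\varepsilon_{2,N}-C^{2\varepsilon}_{2,2N}$. Magnify \eqref{e:N} with $\mm=0$ by a factor of two. The result is \eqref{e:N} on $\T_{2N}$ with mollification scale $2\varepsilon$, noise strength $\tilde s=s/\sqrt2$, and $\mm=\tilde s^2D_1^\varepsilon+\tilde s^4D_2^\varepsilon$.

We show that the $D_j^\varepsilon$ stay bounded as $\varepsilon\to0$, by the small noise argument of \cite[Sec.~6.5]{CCHS}. If not, we can choose $\tilde s\to0$ along a sequence $\varepsilon\to0$ so that this $\mm$ converges to some $D\ne0$. The limit then solves the deterministic equation both with mass $0$ and with mass $D$. This is impossible for a smooth initial condition $x$ with $Dx\ne0$.

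For large $N$ the operators $C^\varepsilon_{j,N}$ do not depend on $N$, because the kernel and the mollifier have compact support. So the bound on $D_j^\varepsilon$ is uniform in $N$. Telescoping over powers of two gives, for small $\varepsilon$,
\[
|N^{-1}C^\varepsilon_{1,1}-C^{N\varepsilon}_{1,N}|\lesssim1\;,\qquad|C^\varepsilon_{2,1}-C^{N\varepsilon}_{2,N}|\lesssim\log N\;.
\]
SYMH is \eqref{e:N} with $N=s=1$ and a fixed $\mm_1$. Its magnification has $s=N^{-1/2}$ and
\[
\mm=N^{-1}\big(N^{-1}C^\varepsilon_{1,1}-C^{N\varepsilon}_{1,N}\big)+N^{-2}\big(C^\varepsilon_{2,1}-C^{N\varepsilon}_{2,N}+\mm_1\big)\;.
\]
We take for $\mm_N$ a limit point as $\varepsilon\to0$.
\end{proof}

\subsection{Solution theory}

We need the local theory of \cite[Secs~5.2--5.3]{CCHS} with its dependence on the volume and on the size of the noise made explicit. Let $K\ge1$ and write $s\xi=\zeta\,\xi/K$. We lift $\xi/K$ to its BPHZ model and treat $\zeta$ as a coefficient of the equation. Each counterterm is homogeneous in the noise, so this produces the same renormalised equation \eqref{e:N}.

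Let $\Psi$ solve the heat equation driven by $\xi/K$ from zero. Let $\tilde\Psi$ be its analogue for the truncated heat kernel, with lift $\tilde{\boldsymbol\Psi}$. Let $\CY$ solve the heat equation driven by $\tilde\Psi\partial\tilde\Psi$ from zero. In \cite[Sec.~5.2]{CCHS}, the solution starting from $x$ is the reconstruction of $\CP x+\zeta\tilde{\boldsymbol\Psi}+\hX$. The remainder solves a fixed point problem $\hX=\CM(\hX)$ in the space $\hat{\mathscr D}^{\gamma,\hat\beta}$ of modelled distributions, for some $\gamma\in(\frac32,2)$. We write $\|\cdot\|_T$ for the norm of this space over $[0,T]$.

\begin{lemma}\label{lem:fixed}
For all $N$, $K\ge1$ and $x\in\CS_N$, there is an event $\Omega(K,x)$ of probability at least $1-CN^3\exp(-K^c)$ on which the following hold for all $T\le1$, $\zeta$ and $\mm$.
\begin{enumerate}[label=(\roman*)]
\item\label{f:poly} The map $\CM$ is a cubic polynomial in $(\hX,\zeta,\mm)$ with coefficients bounded by $C(1+\Theta(x))^3$. With $\varrho=\Theta(x)+|\zeta|+|\mm|$, one has $\|\CM(0)\|_T\lesssim\varrho+\varrho^3$. On the ball of radius $R$, its Lipschitz constant is at most $CT^\kappa(\varrho+R)(1+\varrho+R)$.
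\item\label{f:slice} Suppose this Lipschitz constant is at most $\frac12$ for some $R\ge4\|\CM(0)\|_T$. Then the solution to \eqref{e:N} exists in $\CS_N$ on $[0,T]$, and for $t\in(0,T]$,
\[
X(t)=\CP_tx+\zeta\Psi(t)+\zeta^2\CY(t)+b(t)\;,\qquad\Theta(\Psi(t))+|\CY(t)|_{\CC^{-\kappa}}\lesssim1\;.
\]
Here $b(t)$ is a continuous function. It is linear in $(\hX,\zeta,\zeta^2)$, and $|b(t)|_\infty\lesssim t^{\hat\beta/2}(\|\hX\|_T+|\zeta|+\zeta^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The random objects entering $\CM$ are the model and the distributions
\[
1_{t>0}\xi/K\;,\qquad\tilde\Psi\partial\tilde\Psi\;,\qquad\CP x\,\partial\tilde\Psi\;,\qquad\tilde\Psi\,\partial\CP x\;.
\]
The last two are linear in $x$, and we divide them by $|x|_{\CC^\eta}$. We add to this list the processes $(\Psi,\CN\Psi)$ in $\CC^\eta\times\CB$ and $\CY$ in $\CC^{-\kappa}$. All of these are estimated in \cite[Prop.~3.2, Lems~5.17--5.19]{CCHS}.

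Each of the relevant norms is a maximum, over $N^3$ unit cubes, of seminorms of elements of a Wiener chaos of bounded order. For $K=1$, these seminorms have second moments bounded uniformly in $N$. For the model, this is because only compactly supported kernels are involved. For the other objects, the quoted proofs use only pointwise bounds on the heat kernel at bounded times, and these hold uniformly on $\T_N$. By hypercontractivity, each seminorm exceeds $K$ with probability at most $C\exp(-K^c)$. Every random object is homogeneous of degree at least one in the noise. A union bound thus gives an event $\Omega(K,x)$ on which all the objects built from $\xi/K$ have norm at most $C$.

On this event we apply the estimates of \cite[Sec.~5.3]{CCHS}. They consist of the product and Schauder estimates of \cite[App.~A]{CCHS}, and a bound of order $\Theta(x)$ on the term coming from $\CP x\,\partial\CP x$. All norms are suprema of local quantities. The only non-local operation is convolution with the heat kernel at bounded times, which has Gaussian tails. Hence no constant depends on $N$.

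Apart from $\zeta(\Psi-\tilde\Psi)$, every term of $\CM$ is quadratic or cubic in $(x,\hX,\zeta,\mm)$. The integrands which contain $\hX$ have regularity exponent greater than $\gamma-2$. Their exponent at $t=0$ is at least
\[
\min\big(\hat\beta+\eta-1,\ 2\hat\beta-1,\ 3\eta,\ \hat\beta-\tfrac32-2\kappa\big)>\hat\beta-2\;.
\]
So the short-time estimate \cite[Thm.~A.5]{CCHS} gives a factor $T^\kappa$ in these terms. This proves (i).

The only component of $\hX$ of negative degree comes from the term whose reconstruction is $\zeta^2\CY$. Subtract this term and $\zeta(\Psi-\tilde\Psi)$ from $\hX$. What remains is function-like, so its reconstruction $b$ is its coefficient of $\mathbf 1$. The bound on $b$ is then part of the definition of $\|\cdot\|_T$. As in \cite[Sec.~5.3]{CCHS}, the reconstruction agrees with the solution until the latter leaves $\CS_N$. By \ref{S1} and the continuity of $\Psi$ in $\CS_N$ \cite[Sec.~3]{CCHS}, this does not happen on $[0,T]$.
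\end{proof}

\subsection{Small noise expansion}

Let $\CF_t$ denote the flow of $\partial_tX=\Delta X+X\partial X+X^3$. Unlike \cite{CCHS}, we keep the term $|\Phi|^2\Phi$ in this flow. By the proof of \cite[Prop.~2.9]{CCHS}, which allows any cubic term, $\CF x-\CP x$ is the fixed point of a map which is polynomial in the unknown and in $(x,\CN x)$. For small data this map is a contraction over a unit time interval. Together with parabolic smoothing, this yields $\vartheta_0>0$, independent of $N$, with the following properties for $\Theta(x)<\vartheta_0$.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The flow exists on $(0,4]$, and $|\CF_tx|_{\CC^j}\lesssim_j t^{(\eta-j)/2}\Theta(x)$. Moreover $\CF_1x\in\CC^7$ is a smooth function of $(x,\CN x)\in\CC^\eta\times\CB$, with derivatives bounded uniformly in $N$.
\item\label{F2} Let $A_s$ be the connection of $\CF_{1+s}x$, and let $u_s^{-1}\partial_su_s=-\dd^*A_s$ with $u_0=1$. Then $s\mapsto u_s\cdot\CF_{1+s}x$ is a path with zero forcing.
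\item\label{F3} If $g$ is smooth and $\Theta(g\cdot x)<\vartheta_0$, then $\CF_1(g\cdot x)=v\cdot\CF_1x$ for a smooth $v$, which can be chosen measurably.
\end{enumerate}
Property \ref{F2} is the usual DeTurck transformation, as in \cite[Lem.~B.4]{CCHS}. For smooth $x$, \ref{F3} follows from this transformation and from uniqueness for $\partial_tY=V(Y)$, which is a consequence of \eqref{e:diff} and Gr\"onwall's lemma. It extends to general $x$ by \ref{S2}, \ref{F1} and Arzel\`a--Ascoli. The set of admissible $v$ is compact, so \cite[Thm.~6.9.6]{Bog} gives a measurable choice.

\begin{proposition}\label{prop:step}
There exists $\vartheta\in(0,\vartheta_0)$ such that the following holds for large $N$. Let $x\in\CS_N$ with $\Theta(x)\le\vartheta$, and let $X$ solve the equation of Lemma~\ref{lem:mass} starting from $x$. Let $U(t,s)$ be the propagator of the linearisation of the flow along $\CF_tx$, and set $\Gamma=\int_0^1U(2,s)\xi(s)\,\dd s$.
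\begin{enumerate}[label=(\roman*)]
\item\label{s:exp} With probability at least $1-\exp(-N^c)$, the solution exists on $[0,1]$, one has $\Theta(X(1))<\vartheta_0$, and $J=\CF_1X(1)-\CF_2x$ satisfies
\[
\Theta(X(1),\CF_1x)+|J|_{\CC^7}\le N^{-2/5}\;,\qquad|J-N^{-1/2}\Gamma|_\infty\le N^{-4/5}\;.
\]
\item\label{s:var} Let $A$ be the connection of $\CF_2x$ and let $\varphi\in H^1$. Then $\scal{\Gamma,\varphi}$ is a centred Gaussian with standard deviation between $\frac12\|\varphi\|-2\|\nabla_A\varphi\|$ and $2\|\varphi\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Apply Lemma~\ref{lem:fixed} with $K=N^{1/20}$ and $T=1$. Our equation corresponds to $\zeta=\zeta_N=N^{-9/20}$, and $|\mm_N|\le\zeta_N^2$. For $\zeta\in[0,\zeta_N]$, let $X^\zeta$ be the solution with $\mm=\zeta^2\mm_N/\zeta_N^2$. Thus $X^0=\CF x$ and $X^{\zeta_N}=X$.

If $\vartheta$ is small, $\CM$ is a $\frac12$-contraction of a ball of radius $C\vartheta$ for all these $\zeta$. By the implicit function theorem, the first two $\zeta$-derivatives of its fixed point are bounded uniformly in $N$. By Lemma~\ref{lem:fixed}\ref{f:slice}, the same holds for $X^\zeta(1)-\zeta\Psi(1)$ in $\CC^{-\kappa}$. By \ref{S1} it then holds for $(X^\zeta(1),\CN X^\zeta(1))$ in $\CC^\eta\times\CB$, and by \ref{F1} for $\CF_1X^\zeta(1)$ in $\CC^7$. This gives the first bound, since $C\zeta_N\le N^{-2/5}$.

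The derivative of $\CF_1X^\zeta(1)$ at $\zeta=0$ is $\Gamma/K$. For mollified noise this is variation of constants, because the counterterms and $\mm$ vanish to second order at $\zeta=0$. The identity passes to the limit because the derivative of the fixed point is continuous in the random objects. Taylor's theorem now gives $|J-\zeta_N\Gamma/K|_\infty\lesssim\zeta_N^2$, which is the second bound.

(ii) The linearised equation has the form $\partial_tu=\Delta u+b_1\partial u+b_0u$. By \ref{F1}, $|b_1|\lesssim\vartheta t^{\eta/2}$ and $|b_0|\lesssim\vartheta t^{(\eta-1)/2}$. Both $|b_1|_\infty^2$ and $|b_0|_\infty$ are integrable in time. The energy estimate and Duhamel's formula therefore give $\|U(2,s)-\CP_{2-s}\|_{L^2\to L^2}\lesssim\vartheta$. The variance of $\scal{\Gamma,\varphi}$ is $\int_0^1\|U(2,s)^*\varphi\|^2\dd s$. We conclude using $\|\CP_t\varphi\|\le\|\varphi\|$, $\|\CP_t\varphi-\varphi\|\le\sqrt t\|\nabla\varphi\|$ and $|A|\lesssim\vartheta$.
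\end{proof}

\section{From one scale to the next}\label{sec:scale}

Let $\nu>0$ be a small absolute constant, and put
\[
L=\lfloor N^\nu\rfloor\;,\qquad\Lambda=L^{60}\;,\qquad T_N=\Lambda^{82}\;.
\]
Throughout this section $N$ is large. We write $a\lessapprox b$ if $a\le L^jb$ for an absolute exponent $j$, which does not depend on $\nu$. Only finitely many such exponents occur, and we choose $\nu$ so that every such power of $L$, including $T_N^{10}$, is at most $N^{1/100}$. Define
\[
\CG_N=\big\{x\in\CS_N:\ \Theta(x)\le\vartheta\,,\ |\K(\CF_1x)|_\infty\le\Lambda^{-41}\big\}\;.
\]

\begin{definition}
A \emph{regauged solution} is an adapted process which solves SYMH, or its rescaled version, between finitely many deterministic times, and is acted on by a smooth adapted gauge transformation at each of these times. It equals $\dagger$ after a blow-up.
\end{definition}

\begin{proposition}\label{prop:scale}
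For every $x\in\CG_N$ there is a regauged solution $X$ on $\T_N$ starting from $x$ such that, with probability at least $1-\exp(-N^c)$, it exists up to time $T_N$ and $2X(T_N,2\,\cdot)\in\CG_{N/2}$.
\end{proposition}

The proof is given in Section~\ref{sec:proofscale}.

\subsection{The smoothed path}

Let $(\FF_t)$ be the filtration of the noise. Starting from $x_0=x$, we define $\FF_n$-measurable states $x_n$ with $\Theta(x_n)\le\vartheta$ as follows. Put $y_n=\CF_1x_n$.
\begin{enumerate}
\item If $n=T_N$ or $|\K(y_n)|_\infty>L^{-2}$, stop.
\item Otherwise solve the equation on $[n,n+1]$ starting from $x_n$. Let $x_n'$ be the final value, and let $J_n,\Gamma_n$ be as in Proposition~\ref{prop:step}. If the conclusion of part \ref{s:exp} of that proposition does not hold, say that the step \emph{fails} and stop.
\item Otherwise let $g_n$ be given by Lemma~\ref{lem:gauge} for $y_n$, with $r\in(L/2,L]$, and set $x_{n+1}=g_n\cdot x_n'$.
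\end{enumerate}
Both $y_n$ and $g_n\cdot y_n$ are bounded, so $|g_n|_{\CC^1}\lesssim1$. By \ref{S1} and \ref{S2},
\begin{equation}\label{e:small}
\Theta(x_{n+1})\lesssim\Theta(g_n\cdot y_n)+\Theta(x_n',y_n)\lesssim L^{-1}\;,
\end{equation}
so the construction can continue. Let $\tau$ be the last index for which $x_n$ is defined; note that $\{\tau\ge n\}\in\FF_n$. Performing no gauge transformations after stopping, we obtain the regauged solution of Proposition~\ref{prop:scale}.

We now join the orbits of the $y_n$ by a path $Y$ on $[0,\tau]$. Set $Y(0)=y_0$, and suppose that $Y(n)=w_n\cdot y_n$ with $w_n$ smooth and $\FF_n$-measurable. Let $u_s$ be given by \ref{F2} for $x_n$. For $s\in[0,1)$, define
\[
\hat Y(n+s)=w_nu_s\cdot\CF_{1+s}x_n\;,\qquad(\hat J_n,\hat\Gamma_n)=w_nu_1(J_n,\Gamma_n)\;,\qquad Y(n+s)=\hat Y(n+s)+s\hat J_n\;.
\]
Then $Y(n+1)=w_nu_1\cdot\CF_1x_n'$. By \ref{F3} this equals $w_{n+1}\cdot y_{n+1}$ for a suitable $w_{n+1}$.

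Thus $\hat Y$ solves $\partial_t\hat Y=V(\hat Y)$ between integers and jumps by $\hat J_n$ at time $n+1$. The path $Y$ is its continuous interpolation, with forcing $f=\hat J_n+V(\hat Y)-V(Y)$. After undoing $w_n$, all fields involved are bounded in $\CC^7$ by \ref{F1}. By gauge covariance, and by Lemma~\ref{lem:local}\ref{l:double} applied on each unit interval,
\begin{equation}\label{e:f}
\max_{j\le5}\big(|\nabla_A^jf|+|\nabla_A^j(Y-\hat Y)|\big)\lesssim N^{-2/5}\;,\qquad k\le2L^{-2}\qquad\text{on }[0,\tau]\;.
\end{equation}

\subsection{Escape from critical points}

A \emph{window} is a triple $(n_0,p_0,r)$, where $n_0\le T_N$ is a non-negative integer, $p_0\in\Z^3/N\Z^3$, and $r$ is an integer with $L/2\le r\le T_N^{1/2}$. The \emph{coordinates of the window} are obtained by moving $(n_0,p_0)$ to the origin and passing to units of $r$.

\begin{definition}
A window is \emph{stagnant} if $\tau\ge n_0+L^2r^2$ and, in its coordinates,
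\begin{equation}\label{e:stag}
\max_{j\le4}|\nabla_A^j\K|\le C_1\;,\qquad|V(Y)|+|\partial_tY|+|\nabla_A\partial_tY|\le L^{-4}\;,\qquad\sup_{B_1}k(t,\cdot)\ge\tfrac12
\end{equation}
on $[0,L^2]\times B_{L^3}$.
\end{definition}

\begin{proposition}\label{prop:escape}
There exists $c>0$ such that, for every window, the conditional probability given $\FF_{n_0}$ that it is stagnant is at most $1-c$.
\end{proposition}

The idea is that any two stagnant continuations of the same past stay very close to each other. This pins down the component of the noise along an unstable direction to within much less than its standard deviation. We use the following form of the Agmon--Nirenberg inequality.

\begin{lemma}\label{lem:AN}
Let $\sq_t$ be symmetric forms on a Hilbert space. Suppose that $a(t)$ satisfies $\scal{\dot a,b}+\sq_t(a,b)=\scal{h,b}$ for all $b$ in the form domain, together with the product rule $\frac{\dd}{\dd t}\sq_t(a,a)=2\scal{h-\dot a,\dot a}+\dot\sq_t(a,a)$. Let $\sn=\|a\|^2+\theta^2$ for a constant $\theta$, and $\rho=\sq_t(a,a)/\sn$. Then, as long as $\sn>0$,
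\[
\dot\rho\le\frac{\frac12\|h\|^2+\dot\sq_t(a,a)}{\sn}\;,\qquad\Big|\frac{\dot\sn}{\sn}+2\rho\Big|\le\frac{2\|h\|}{\sqrt\sn}\;.
\]
\end{lemma}

\begin{proof}
The second bound follows by taking $b=a$. For the first, let $e=\dot a-h/2$. Then $2\scal{h-\dot a,\dot a}=\frac12\|h\|^2-2\|e\|^2$, and
\[
-\sq_t(a,a)\,\dot\sn=2\scal{\dot a-h,a}\scal{\dot a,a}\le2\scal{e,a}^2\le2\|e\|^2\sn\;.
\]
The terms in $\|e\|^2$ cancel in the quotient rule.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
We fix the noise up to time $n_0$, so that $Y(n_0)$ is deterministic. If the window cannot be stagnant there is nothing to prove. Otherwise we fix one stagnant realisation $Y'$ of the path, with forcing $f'$. \emph{Everything built from $Y'$ is deterministic from now on.} In Steps 1--3, $Y$ is an arbitrary stagnant realisation and we use the coordinates of the window. In these coordinates, the left side of the first bound in \eqref{e:f} is $\lessapprox N^{-2/5}$.

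\medskip\noindent\emph{Step 1: stagnant paths are close.} Let $a=Y-Y'$, so that $a(0)=0$. Integrating \eqref{e:stag} in time gives $|a|+|\nabla_Aa|\lesssim L^{-2}$ on $[0,L^2]\times B_{L^3}$. Write $D=D_{\bar Y}$ and $M=M(\bar\K)$ as in \eqref{e:diff}. Then
\[
\dot a=-D^*Da-Ma+f-f'\;.
\]
By \eqref{e:stag}, $M$ and $Da=\K(Y)-\K(Y')$ are bounded, while $\dot D$ and $\dot M$ are multiplication operators of size $O(L^{-4})$.

Let $\phi=(e^{-|p|/L^2}-e^{-L})_+$. It vanishes outside $B_{L^3}$ and satisfies $|\nabla\phi|\le L^{-2}(\phi+e^{-L})$. We apply Lemma~\ref{lem:AN} in $L^2(\phi^2\dd p)$, with norm $\|\cdot\|_\phi$, to
\[
\sq_t(a,b)=\int\phi^2\,(Da\cdot Db+Ma\cdot b)\;.
\]
Integration by parts gives $h=f-f'+\phi^{-1}\nabla\phi*Da$. Hence we can choose a constant $\theta$ with
\[
N^{-2/5}\le\theta\lessapprox N^{-2/5}\;,\qquad\|h\|_\phi\lesssim L^{-2}(\|Da\|_\phi+\theta)\;.
\]
Since $\|Da\|_\phi^2\le(\rho+C)\sn$, the lemma gives $\dot\rho\lesssim L^{-4}(\rho+C)$. As $\rho(0)=0$, we have $\rho\le1$ on $[0,L^2]$. Therefore, on this interval,
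\begin{equation}\label{e:freq}
\|Da\|_\phi^2\lesssim\sn\;,\qquad\dot\rho\le CL^{-4}\;,\qquad|\dot\sn/\sn+2\rho|\lesssim L^{-2}\;.
\end{equation}
Suppose that $\rho(t)\le-1/L$ for some $t\le L$. Then $\rho\le-1/(2L)$ on $[L,L^2]$, and so $\sn(L^2)\ge\theta^2e^{L/3}$. This is impossible because $\sn\lessapprox1$. Hence $\rho\ge-1/L$ on $[0,L]$, and \eqref{e:freq} gives $\sn\le e^3\theta^2$ there.

We have $\phi\gtrsim1$ on $B_{2L^2}$. Since $|a|$ is $1$-Lipschitz and at most $1$, it follows that $|a(t,p)|^5\lesssim\sn(t)$ for $p\in B_{L^2}$. By \eqref{e:f}, these bounds carry over to $\hat a=\hat Y-Y'$. Thus, for $t\in[0,L]$,
\begin{equation}\label{e:close}
\|\hat a\|_{L^2(B_{L^2})}+\|\K(\hat Y)-\K(Y')\|_{L^2(B_{L^2})}\lessapprox N^{-2/5}\;,\qquad\sup_{B_{L^2}}|\hat a|\lessapprox N^{-4/25}\;.
\end{equation}

\medskip\noindent\emph{Step 2: a growing solution of the adjoint equation.} Let $\mathcal V$ be the completion of $\CC_c^\infty(B_{L^3},E)$ in the norm $\|\psi\|+\|\mathsf d\psi\|$. On $\mathcal V$, the forms $\Q_t=\Q_{Y'(t)}$ are symmetric, bounded, Lipschitz in $t$, and coercive after adding a multiple of the $L^2$ product. For such forms, the Cauchy problem with data in $\mathcal V$ has a solution which is $H^1$ in time with values in $L^2$, is continuous with values in $\mathcal V$, and obeys the product rule \cite{ADLO,Dier}. We solve backwards in time
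\[
\scal{\dot\psi,b}=\Q_t(\psi,b)\qquad(b\in\mathcal V\,,\ t\in[0,L])\;,
\]
where $\psi(L)$ is given by Corollary~\ref{cor:unstable} for $Y'(L)$.

Apply Lemma~\ref{lem:AN} in reversed time, with $h=0$ and $\theta=0$. As in Step~1, $\dot\rho\lesssim L^{-4}(\rho+C)$. Initially $\rho\le-\lambda$, so $-C\le\rho\le-\lambda/2$ throughout. With $S=\|\psi(0)\|$, we obtain
\begin{equation}\label{e:growth}
\lambda\le-\frac{\dd}{\dd t}\log\|\psi\|^2\le C\;,\qquad\|D_{Y'}\psi\|\lesssim\|\psi\|\;,\qquad S\ge e^{\lambda L/2}\;.
\end{equation}
Taking $b=e^{2|p|}\psi$ gives $-\frac{\dd}{\dd t}\|e^{|p|}\psi\|^2+\|e^{|p|}D_{Y'}\psi\|^2\lesssim\|e^{|p|}\psi\|^2$. Hence
\begin{equation}\label{e:tail}
\sup_{t\le L}\int_{|p|\ge L^2/2}|\psi|^2+\int_0^L\!\!\int_{|p|\ge L^2/2}|D_{Y'}\psi|^2\le e^{CL-L^2}\le e^{-L}\;.
\end{equation}

The operator $D_{Y'}$ does not control the divergence of the one-form part $\psi^A$. We recover it from gauge invariance. For $\omega\in\CC_c^\infty(B_{L^3},\g)$, let $\omega_X=\omega X-(\dd\omega,0)=(-\dd_A\omega,\omega\Phi)$. Differentiating $V(e^{s\omega}\cdot X)=e^{s\omega}V(X)$ gives $H_X\omega_X=-\omega V(X)$. Therefore
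\[
\frac{\dd}{\dd t}\scal{\psi,\omega_{Y'}}=\scal{\psi,\omega(\partial_tY'-V(Y'))}=\scal{\psi,\omega f'}\;.
\]
By \eqref{e:growth}, $|\scal{\psi(t),\omega_{Y'(t)}}|\lesssim\big(1+\int_t^L\|\psi\|\big)\|\omega\|\lesssim\|\psi(t)\|\,\|\omega\|$. Thus $\|\dd_{A'}^*\psi^A\|_{L^2(B_{L^3})}\lesssim\|\psi\|$.

Let $\chi$ be a cutoff supported in $B_{L^2}$, equal to $1$ on $B_{L^2/2}$, with $|\nabla\chi|\le1$. Put $\tilde\psi=\chi\psi$. By \eqref{e:Weitz}, \eqref{e:growth} and \eqref{e:tail},
\begin{equation}\label{e:H1}
\|\nabla_{A'}\tilde\psi(t)\|\lesssim\|\psi(t)\|\le2\|\tilde\psi(t)\|\qquad\text{for all }t\in[0,L]\;.
\end{equation}

\medskip\noindent\emph{Step 3: stagnation constrains the noise.} Between jumps, $\partial_t\hat a=-H_{Y'}\hat a+\mathcal R-f'$, where $\mathcal R$ is the right side of \eqref{e:rem} for the pair $(\hat Y,Y')$. So
\[
\frac{\dd}{\dd t}\scal{\hat a,\tilde\psi}=\big[\Q_t(\chi\hat a,\psi)-\Q_t(\hat a,\chi\psi)\big]+\scal{\mathcal R,\tilde\psi}-\scal{f',\tilde\psi}\;.
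\]
The bracket is an integral over the support of $\nabla\chi$. Since $\hat a$ and $D_{Y'}\hat a$ are bounded, \eqref{e:tail} shows that its time integral is at most $1$ in absolute value. By \eqref{e:close} and \eqref{e:growth},
\[
|\scal{\mathcal R,\tilde\psi}|\lessapprox N^{-2/5}N^{-4/25}S=N^{-14/25}S\;.
\]
The last term is deterministic. The boundary term vanishes at $t=0$ and is at most $1$ at $t=L$. Since $S\ge N$, the sum of the jumps of $\scal{\hat a,\tilde\psi}$ in $(0,L]$ differs from a deterministic number by $\lessapprox N^{-14/25}S$.

We return to the original coordinates on $\T_N$. For $n_0\le n<n_0+Lr^2$, define the deterministic functions
\[
\varphi_n(p)=r^{-3/2}\,\tilde\psi\Big(\frac{n+1-n_0}{r^2},\frac{p-p_0}r\Big)\;,\qquad\bar S^2=\sum_n\|\varphi_n\|^2\;.
\]
They are supported in a ball of radius $L^2r<N/2$. By \eqref{e:growth} and \eqref{e:H1}, $\bar S\gtrsim S$. The jumps above equal $r^{-1/2}\scal{\hat J_n,\varphi_n}$. Using $|\hat J_n-N^{-1/2}\hat\Gamma_n|\le N^{-4/5}$, we find a deterministic $\alpha\in\R$ such that
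\begin{equation}\label{e:pinned}
\Big|\sum_n\scal{\hat\Gamma_n,\varphi_n}-\alpha\Big|\lessapprox N^{-3/50}\bar S\qquad\text{whenever the window is stagnant.}
\end{equation}

\medskip\noindent\emph{Step 4: anti-concentration.} Given $\FF_n$, on $\{\tau\ge n\}$, the variable $\scal{\hat\Gamma_n,\varphi_n}$ is a centred Gaussian. Its standard deviation $s_n$ is $\FF_n$-measurable. By gauge covariance, Proposition~\ref{prop:step}\ref{s:var} applies to it with the connection $\hat A$ of $\hat Y((n+1)-)$. If the window is stagnant, \eqref{e:close} and \eqref{e:H1} give $\|\nabla_{\hat A}\varphi_n\|\lesssim r^{-1}\|\varphi_n\|$. Since $r\ge L/2$, in that case
\begin{equation}\label{e:sd}
\tfrac14\|\varphi_n\|\le s_n\le2\|\varphi_n\|\;.
\end{equation}
Set $\gamma_n=\scal{\hat\Gamma_n,\varphi_n}$ on the $\FF_n$-measurable event that $\tau\ge n$ and \eqref{e:sd} holds. Set $\gamma_n=\int_n^{n+1}\scal{\xi(s),\varphi_n}\dd s$ on its complement. Then $Z=\sum_n\gamma_n$ is a sum of conditionally centred Gaussians whose standard deviations always satisfy \eqref{e:sd}. Hence
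\[
\E Z=0\;,\qquad\E Z^2\ge\bar S^2/16\;,\qquad\E e^{uZ}\le e^{2u^2\bar S^2}\quad(u\in\R)\;.
\]
It follows that $\E(Z-\alpha)^4\lesssim\bar S^4+\alpha^4\lesssim(\E(Z-\alpha)^2)^2$. By the Paley--Zygmund inequality, $|Z-\alpha|\ge\bar S/8$ with probability at least $c$. When the window is stagnant, $Z$ equals the sum in \eqref{e:pinned}, so this event does not occur.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:scale}}\label{sec:proofscale}

A \emph{run} is a family of $L$ consecutive windows $(n_0+iL^2r^2,p_0,r)$, $0\le i<L$. Whether a window is stagnant is determined by the noise up to its final time. By Proposition~\ref{prop:escape}, all windows of a given run are stagnant with probability at most $(1-c)^L$. There are at most $N^4$ runs and at most $T_N$ steps. So, with probability at least $1-\exp(-N^c)$, no step fails and no run is entirely stagnant. We work on this event.

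We check the hypotheses of Proposition~\ref{prop:decay} on $[0,\tau]$ for $k=|\K(Y)|$ and $v=|V(Y)|^2$. Hypothesis \ref{d:b} follows from \eqref{e:f} and Lemma~\ref{lem:local}\ref{l:energy}.

Suppose that \ref{d:a} fails at a $\Lambda$-peak $z=(t,p)$ of radius $r'$. By \eqref{e:f}, $r=\lfloor r'\rfloor$ satisfies $L/2\le r\le T_N^{1/2}$. In units of $r$,
\[
k(z)\ge\tfrac34\;,\qquad k\le4\text{ on }Q(z,\Lambda)\;,\qquad\int_{Q(z,\Lambda)}|V(Y)|^2\le\Lambda^{-1}\;.
\]
By Lemma~\ref{lem:local}\ref{l:Shi}, $|\nabla_A^j\K|\le C_1$ for $j\le4$ on $Q(z,\Lambda/2)$. In particular $V$, $\nabla_AV$, $\nabla_A^2V$ and $\partial_tV=-H_Y\partial_tY$ are bounded there. So $|V|$ is a Lipschitz function of four variables, and the integral bound gives $|V|^6\lesssim\Lambda^{-1}$ on $Q(z,\Lambda/3)$. Interpolating along lines between $V$ and $\nabla_A^2V$ gives $|\nabla_AV|\lesssim\Lambda^{-1/12}=L^{-5}$ on $Q(z,\Lambda/4)$. Together with \eqref{e:f}, we get on this cylinder
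\[
|V(Y)|+|\partial_tY|+|\nabla_A\partial_tY|+|\partial_t\K|\lesssim L^{-5}\;.
\]
In particular $k\ge\frac12$ at the spatial location of $z$ during the last $2L^3$ units of time.

Now take the run with parameter $r$ which ends at time $\lfloor t\rfloor$ and is centred at a lattice point nearest to $p$. Its windows lie in the above cylinder, and we have just shown that all of them are stagnant. This is a contradiction, so \ref{d:a} holds.

Proposition~\ref{prop:decay} gives $k(t,\cdot)\le\Lambda^{40}/t$ on $[0,\tau]$. Since $x\in\CG_N$, Lemma~\ref{lem:local}\ref{l:double} also gives $k\le2\Lambda^{-41}$ for $t\le c\Lambda^{41}$. Hence $k\le C\Lambda^{-1}\le L^{-2}$ on all of $[0,\tau]$. The construction therefore did not stop because of the curvature, so $\tau=T_N$ and
\[
|\K(\CF_1x_\tau)|_\infty\le\Lambda^{40}/T_N=\Lambda^{-42}\;.
\]
By \ref{F2} and Lemma~\ref{lem:local}\ref{l:double}, $|\K(\CF_4x_\tau)|_\infty\le2\Lambda^{-42}$. Let $\tilde x=2x_\tau(2\,\cdot)$. Then $|\K(\CF_1\tilde x)|_\infty\le8\Lambda^{-42}$, and $\Theta(\tilde x)\lesssim L^{-1}$ by \eqref{e:small} and \eqref{e:down}. Since $\Lambda$ is non-decreasing in $N$, we conclude that $\tilde x\in\CG_{N/2}$.\qed

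\section{Markov process on gauge orbits}\label{sec:Markov}

\subsection{Proof of Theorem~\ref{thm:global}}

Gauge covariance of the renormalised equation enters our argument only through the next lemma.

\begin{lemma}\label{lem:compare}
Let $X$ be a regauged solution on $\T^3$ starting from $x$. Then $P_t(\pi x,O)\ge\PP(X(t)\in\pi^{-1}O)$ for every Borel set $O\subset\OO$.
\end{lemma}

\begin{proof}
Follow $X$ until time $t$, or until $\Sigma(X)\ge K$ if this happens first. From then on, follow the procedure in the proof of \cite[Thm.~7.5(i)]{CCHS}. The resulting process is generative, so its projection has law $P_t(\pi x,\cdot)$ at time $t$. On $\{X(t)\ne\dagger\}$ the function $\Sigma(X)$ is bounded on $[0,t]$. The claim follows by letting $K\to\infty$.
\end{proof}

Let $t_N=\sum_{N'>N}T_{N'}/N'^2$, the sum being over powers of two. For large $N$, we have $N^{-2}\le t_N\le N^{-3/2}$.

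\begin{proposition}\label{prop:descent}
For all sufficiently large $N$ and all $x\in\CS$, there is a regauged solution starting from $x$ such that
\[
\PP\big(X(t_N)\ne\dagger\,,\ \Theta(X(t_N))\le CN^3\big)\ge1-\exp(-N^c)\;.
\]
The constants and the threshold for $N$ do not depend on $x$.
\end{proposition}

\begin{proof}
Let $N_*>N$, and solve SYMH up to time $t_{N_*}$. Solutions are continuous at time $0$. So, if $N_*$ is large depending on $x$ and $N$, then $\Theta(X(t_{N_*}))\le\Theta(x)+1$ with probability at least $1-e^{-N}$. Increasing $N_*$ if necessary, \eqref{e:up} and \ref{F1} show that $X(t_{N_*})^{(N_*)}\in\CG_{N_*}$ on this event.

Now apply Proposition~\ref{prop:scale} successively at the scales $N'=N_*,N_*/2,\dots,2N$. The stage at scale $N'$ lasts for a time $T_{N'}/N'^2$ on $\T^3$, so the last stage ends exactly at time $t_N$. Outside an event of probability $e^{-N}+\sum_{N'>N}\exp(-N'^c)$, we obtain $X(t_N)^{(N)}\in\CG_N$. We conclude by \eqref{e:down}.
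\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By Lemma~\ref{lem:compare} and Proposition~\ref{prop:descent},
\begin{equation}\label{e:uniform}
\inf_{o\in\OO}P_{t_N}\big(o,\{\Theta\le CN^3\}\big)\ge1-\exp(-N^c)\;.
\end{equation}
The Markov property gives $P_t(o,\{\dagger\})\le(1+tN^2)\exp(-N^c)$. Letting $N\to\infty$ proves (i).

For (ii), take the largest $N$ such that the bound $CN^3$ in \eqref{e:uniform} is at most $K$. If the constant in (ii) is large enough, then $N$ is large and $t_N\le t$. We apply \eqref{e:uniform} starting from time $t-t_N$.
\end{proof}

\subsection{Coupling two solutions}

In this subsection $N=1$ and we make no gauge transformations. Let $p_t(x,\cdot)$ be the sub-probability measure on $\CS$ given by the law at time $t$ of the solution to SYMH starting from $x$.

\begin{proposition}\label{prop:couple}
For every $R_0$ there exist $t,c>0$ such that, whenever $\Theta(x),\Theta(x')\le R_0$ and $O\subset\CS$ is Borel,
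\[
p_t(x,O)+p_t(x',\CS\setminus O)\ge c\;.
\]
\end{proposition}

We will shift the noise of one solution so that it meets the other. The next lemma is one step of this procedure.

\begin{lemma}\label{lem:contract}
Let $K$ be large and $T=K^{-9/\kappa}$. Let $\Theta(x)\le K$, and let $u$ be continuous with $|u|_\infty\le K$. Put $h(t)=-T^{-1}\CP_tu$ for $t\in[0,T]$. Let $X$ solve SYMH from $x$ with noise $\xi$, and let $X'$ solve it from $x+u$ with noise $\xi+h$. Then, on $\Omega(K,x)$, both solutions exist on $[0,T]$, and $X'(T)-X(T)$ is a continuous function bounded by $\frac14|u|_\infty$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:fixed} with $\zeta=K$. Then $\|\CM(0)\|_T\lesssim K^3$, and the Lipschitz constant of $\CM$ on the ball of radius $K^4$ is at most $C/K$.

The function $w(t)=(1-t/T)\CP_tu$ solves $(\partial_t-\Delta)w=h$, with $w(0)=u$ and $w(T)=0$. Its derivatives of parabolic order $j$ are $O(t^{-j/2}|u|_\infty)$. So its Taylor lift satisfies $\|w\|_T\lesssim T^{-\hat\beta/2}|u|_\infty$.

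The solution $X'$ is the reconstruction of $\CP x+\zeta\tilde{\boldsymbol\Psi}+\hX'$, where $\hX'=w+\CM(\hX')$. For mollified noise this is Duhamel's formula, with $h$ mollified in the equation for $w$. It passes to the limit because $h$ is bounded and $\gamma<2$.

Both $\CM$ and $w+\CM$ are contractions of the above ball. Hence $\|\hX'-\hX\|_T\le2\|w\|_T$, and $\|\hX'-\hX-w\|_T\lesssim K^{-1}\|w\|_T$. Since $w(T)=0$, the decomposition in Lemma~\ref{lem:fixed}\ref{f:slice} gives
\[
|X'(T)-X(T)|_\infty\lesssim T^{\hat\beta/2}K^{-1}\|w\|_T\lesssim K^{-1}|u|_\infty\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:couple}]
Choose $K\ge R_0$ so large that $\Omega(K,x)\cap\Omega(K,x')$ has probability at least $\frac34$, and let $t=K^{-9/\kappa}$. Run the solutions $X$ and $X'$ from $x$ and $x'$ with the same noise up to time $s_0=t/2$. The terms $\Psi$ and $\CY$ in Lemma~\ref{lem:fixed}\ref{f:slice} are the same for both. So, on the above event, $X$ exists on $[0,t]$, the difference $u_0=X'(s_0)-X(s_0)$ is continuous, and
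\[
|u_0|_\infty+\sup_{s\in[s_0,t]}\Theta(X(s))\le R_1\;,
\]
where $R_1$ depends only on $R_0$.

For a small $\ell_0>0$, let $\ell_n=2^{-n}\ell_0$, $s_{n+1}=s_n+\ell_n$ and $K_n=\ell_n^{-\kappa/9}$. Put $u_n=X'(s_n)-X(s_n)$. As long as $\Theta(X(s_n))\le R_1$ and $u_n$ is continuous with $|u_n|_\infty\le4^{-n}R_1$, we drive $X'$ on $[s_n,s_{n+1}]$ by $\xi+h$, where $h(s)=-\ell_n^{-1}\CP_{s-s_n}u_n$. At all other times, and after the first failure of these conditions, we set $h=0$. Then $h$ is adapted, and
\[
\int\|h(s)\|^2\,\dd s\le\sum_n16^{-n}R_1^2/\ell_n=:I<\infty\;.
\]

Take $\ell_0$ so small that $s_\infty=\lim s_n<t$, that $K_0\ge R_1$, and that the exceptional probabilities $C\exp(-K_n^c)$ sum to at most $\frac14$. We apply Lemma~\ref{lem:contract} conditionally on $\FF_{s_n}$ for each $n$. With probability at least $\frac12$, $X$ exists on $[0,t]$ and the conditions hold for every $n$. On this event $X'(s_n)\to X(s_\infty)$ in $\CS$, by \ref{S1}. Hence $X'$ does not blow up at $s_\infty$ and agrees with $X$ from then on. In particular $X'(t)=X(t)\in\CS$.

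By Girsanov's theorem, $\xi+h$ is a white noise under an equivalent measure $\mathbf Q$. By the Cauchy--Schwarz inequality, $\PP(\cdot)\le e^{I/2}\mathbf Q(\cdot)^{1/2}$. Under $\mathbf Q$, the process $X'$ solves SYMH from $x'$. Therefore
\[
\tfrac12\le\PP(X(t)\in O)+\PP(X'(t)\in\CS\setminus O)\le p_t(x,O)+e^{I/2}\,p_t(x',\CS\setminus O)^{1/2}\;,
\]
which implies the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ergodic}}

Fix $N$ so that the probability in Proposition~\ref{prop:descent} is at least $\frac12$. Let $t$ and $c$ be given by Proposition~\ref{prop:couple} for $R_0=CN^3$, and put $t_*=t_N+t$.

Given $o\in\OO$, start the regauged solution of Proposition~\ref{prop:descent} from a representative of $o$, and continue it by SYMH after time $t_N$. Let $\nu_o$ be its law at time $t_N$, restricted to $\{\Theta\le R_0\}$. This measure has mass at least $\frac12$. By Lemma~\ref{lem:compare} and Proposition~\ref{prop:couple}, for all $o,o'\in\OO$ and all Borel $O\subset\OO$,
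\[
P_{t_*}(o,O)+P_{t_*}(o',\OO\setminus O)\ge\iint\big[p_t(x,\pi^{-1}O)+p_t(x',\CS\setminus\pi^{-1}O)\big]\,\nu_o(\dd x)\,\nu_{o'}(\dd x')\ge\frac c4\;.
\]
By Theorem~\ref{thm:global}(i), $P_{t_*}$ is a Markov kernel on $\OO$, and the last bound says that
\[
P_{t_*}(o',O)-P_{t_*}(o,O)\le1-c/4\;.
\]
So $P_{t_*}$ is a strict contraction of the complete metric space of probability measures on $\OO$ with the total variation distance. Let $\mu$ be its unique fixed point. For every $s\ge0$, the measure $\mu P_s$ is also a fixed point, so $\mu$ is invariant. Uniqueness and exponential convergence follow from the contraction property. The tail bound follows from $\mu=\mu P_1$ and Theorem~\ref{thm:global}(ii).\qed

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Section\\
\midrule
$\K$, $k$ & The triple $(F_A,\dd_A\Phi,|\Phi|^2/\sqrt2)$ and its length & \ref{sec:notation}, \ref{sec:det}\\
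$V$, $H_X$, $\Q_X$ & Negative gradient, Hessian, and Hessian form & \ref{sec:notation}\\
$\CS$, $\OO$, $\Theta$ & State space, orbit space, and size of a state & \ref{sec:notation}\\
$P_t$ & Transition function on gauge orbits & \ref{sec:notation}\\
$\CF_t$ & Deterministic flow with DeTurck term & \ref{sec:rescaled}\\
$J$, $\Gamma$ & Smoothed error in one step, and its Gaussian part & \ref{sec:rescaled}\\
$L$, $\Lambda$, $T_N$ & Small powers of the magnification $N$ & \ref{sec:scale}\\
$\CG_N$ & States under control at scale $1/N$ & \ref{sec:scale}\\
$\hat Y$, $Y$, $f$ & Smoothed solution, its interpolation, and its forcing & \ref{sec:scale}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
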